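\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[margin=2cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks[4]

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\gb}{\mathsf{b}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sR}{\mathsf{R}}

\begin{document}

\title{The Vlasov--Poisson System in Non-convex Domains:\\ Generic Well-posedness and Non-uniqueness for Smooth Data}
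\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Vlasov--Poisson system with specular reflection at a grounded wall in an arbitrary smooth bounded domain of $\R^3$. The well-posedness theory of this problem, and of the plasma-charge model built on it, has relied on convexity. We prove that without convexity, for one or two species, global solutions with bounded velocities always exist and are unique for a residual set of data. Our main result is that uniqueness fails in general, even if the domain and the data are $C^\infty$. We construct a smooth domain and a neutral two-species datum in $C_c^\infty$, vanishing near the wall, with two compactly supported, energy conserving solutions that separate while both are still continuous. One of them has no electric field, and the other generates a field spontaneously. The wall carries a sequence of small chains of mirrors, each of which amplifies the field emitted by the preceding one.

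{\bf MR Subject Classification:} 35Q83 (Primary), 35A02, 37C83, 82D10 (Secondary)
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Omega\subset\R^3$ be a bounded $C^\infty$ domain and $\Pi=\Omega\times\R^3$. A collisionless plasma in $\Omega$, made of two species of opposite charge, is governed by the Vlasov--Poisson system
\begin{align}
&\partial_tf^\pm+v\cdot\nabla_xf^\pm+\mu_\pm E\cdot\nabla_vf^\pm=0,\label{eq-V}\\
&E=\nabla_x\phi,\quad\Delta\phi=\rho^+-\rho^-,\quad\rho^\pm(t,x)=\int_{\R^3}f^\pm(t,x,v)\dd v.\label{eq-P}
\end{align}
Here $f^\pm\ge0$ are the distribution functions, $\mu_+=1$ and $\mu_-=-\mu$ with $0<\mu\le1$. Up to a change of units and of the sign of all charges, this covers arbitrary masses and charges. The one-species system is the case $f^-=0$. The wall is a grounded conductor which reflects the particles elastically:
\begin{equation}\label{eq-BC}
\begin{gathered}
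f^\pm(0,x,v)=\mathring f^\pm(x,v),\\
\phi(t,x)=0,\quad f^\pm(t,x,v)=f^\pm(t,x,\mathcal R_xv)\quad\text{for }x\in\partial\Omega.
\end{gathered}
\end{equation}
In \eqref{eq-BC}, $n_x$ is the outer normal and $\mathcal R_xv=v-2(v\cdot n_x)n_x$. The problem degenerates on the grazing set $\{x\in\partial\Omega,\ v\cdot n_x=0\}$. If $\Omega$ is not convex, particles reach this set from the interior, and no assumption on the support of the data near the wall keeps them away from it. We ask whether \eqref{eq-V}--\eqref{eq-BC} is well posed in such a domain.

\subsection{Background}

In the whole space, global classical solutions were obtained in \cite{Pfa92,Sch91,LP91}. Uniqueness holds there for compactly supported weak solutions \cite{Rob97}, and more generally for solutions with bounded spatial density \cite{Loe06}.

A wall can destroy $C^1$ regularity \cite{Guo95}. The velocity lemma of \cite{Guo94,Guo95} isolates the grazing set, and it led to global well-posedness with specular reflection in a half-space \cite{Guo94,HV09} and in convex domains \cite{HV10,HJV13,CI23}. Wu \cite{Wu26a} recently extended this theory to plasmas with moving point charges. Convexity enters all of these works through the velocity lemma.

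In general domains, weak solutions exist \cite{Ale93,BA94}, and Lagrangian solutions were constructed in \cite{FR18}. For one species, Wu \cite{Wu26b} proved propagation of velocity moments and a time-integrable bound on $\|E\|_\infty$ in every $C^3$ domain. His uniqueness statement is again for convex domains. It is classical that a single billiard trajectory in a smooth domain can behave pathologically near grazing \cite{Tay76,Hal77}. Such trajectories form a null set \cite{MPPP76}, so they do not affect the linear transport of a bounded function. To our knowledge, the uniqueness question for the nonlinear problem has remained open.

Non-uniqueness for Vlasov--Poisson systems without a wall has been found very recently. Iacobelli \cite{Iac26} treats a forced equation in one dimension. Huang, Wu and Xiong \cite{HWX26} treat the unforced system in $\R^3$, for data in $L^1\cap L^\infty$ with unbounded velocities. These examples necessarily lie outside the classes of \cite{Rob97,Loe06}. The example given here has smooth data, no forcing, bounded velocities and bounded densities, so that the loss of uniqueness is caused by the wall.

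\subsection{Main results}

Let $\omega(r)=r\log(e+1/r)$. A field $E$ on $[0,T]\times\bar\Omega$ is called \emph{admissible} if it is continuous and $|E(t,x)-E(t,x')|\le C\omega(|x-x'|)$. Its characteristics $Z^\pm(t,z)=(X^\pm,V^\pm)(t,z)$ solve
\[
\dot X=V,\quad\dot V=\mu_\pm E(t,X),\quad Z^\pm(0,z)=z,
\]
with $V$ replaced by $\mathcal R_XV$ when $X\in\partial\Omega$. A characteristic is \emph{regular} if it meets the wall finitely many times, and always transversally. By Lemma~\ref{lem-flow}, almost every characteristic is regular and $Z^\pm(t,\cdot)$ preserves Lebesgue measure.

\begin{definition}
A \emph{strong solution} on $[0,T]$ is a pair of bounded functions $f^\pm\ge0$ with bounded support in $[0,T]\times\bar\Pi$, whose field is admissible, such that $f^\pm(t,Z^\pm(t,z))=\mathring f^\pm(z)$ for every $t$ and almost every $z$. It is \emph{global} if this holds for every $T$.
\end{definition}

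Strong solutions are weak solutions, and they conserve the energy and all $L^p$ norms. The first two results hold for one or two species.

\begin{theorem}[Global existence]\label{thm-existence}
Let $\Omega$ be any bounded $C^\infty$ domain. If $\mathring f^\pm\ge0$ are bounded and have bounded support, then \eqref{eq-V}--\eqref{eq-BC} has a global strong solution.
\end{theorem}

\begin{theorem}[Generic well-posedness]\label{thm-generic}
Let $\Omega$ be any bounded $C^\infty$ domain and let $\bar f^\pm\ge0$ be bounded with bounded support. Give $\mathcal X=\{\mathring f:0\le\mathring f^\pm\le\bar f^\pm\}$ the $L^1$ distance. There is a dense $G_\delta$ set $\mathcal X_0\subset\mathcal X$ such that each $\mathring f\in\mathcal X_0$ has exactly one global strong solution $f$. If $\mathring f_j\to\mathring f\in\mathcal X_0$ in $\mathcal X$ and $f_j$ are any corresponding global strong solutions, then $f_j(t)\to f(t)$ in $L^1$ for every $t$.
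\end{theorem}

Taking $\bar f=\mathring f$, we see that any datum has a unique global solution after an arbitrarily small amount of mass is deleted. The principal result of the paper is that the deletion cannot be dispensed with, even for smooth data.

\begin{theorem}[Non-uniqueness for smooth data]\label{thm-main}
There is a function $W\in C^\infty(\R^2)$, vanishing to infinite order at the origin, with the following property. Let $\Omega$ be any bounded $C^\infty$ domain which coincides with $\{x_2>W(x_1,x_3)\}$ in a neighbourhood of the origin, and let $0<\mu\le1$. Then there are $T>0$ and $0\le\mathring f\in C_c^\infty(\Pi)$ such that \eqref{eq-V}--\eqref{eq-BC} with $\mathring f^+=\mathring f^-=\mathring f$ has two global strong solutions for which the following hold.
\begin{enumerate}[(i)]
\item The field of the first solution vanishes identically.
\item The second agrees with the first on $[0,T]$, but its field is non-zero at a sequence of times decreasing to $T$.
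\item Both are smooth for $t\le T$ and continuous on $[0,2T]\times\bar\Pi$. On $[0,2T]$, all their characteristics issued from $\{\mathring f>0\}$ are regular.
\end{enumerate}
The time $T$ and any given $C^j$ norm of $\mathring f$ can be made arbitrarily small.
\end{theorem}

\begin{remark}
The condition on $\Omega$ is local. Hence the domains of Theorem~\ref{thm-main} are $C^1$-dense among smooth domains; for instance, they come arbitrarily $C^1$-close to a ball.
\end{remark}

\begin{remark}
The proof of Theorem~\ref{thm-main} uses the presence of two species, whose fields cancel, and it uses the Dirichlet condition. We do not know whether uniqueness can fail for a single species, or in a real analytic domain. Point charges are not treated in this paper.
\end{remark}

\subsection{Main ideas and contributions}

Theorems~\ref{thm-existence} and \ref{thm-generic} are proved without a velocity lemma.
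\begin{itemize}
\item \textit{Unfolding.} In normal coordinates a reflected trajectory unfolds to a curve with bounded acceleration, however many times it bounces. The argument of Pfaffelmoser and Schaeffer \cite{Pfa92,Sch91} then applies directly. For one species, the resulting velocity bound also follows from \cite{Wu26b}.

\item \textit{Deleting the grazing trajectories.} A fixed point argument removes from the datum the particles which will come close to grazing in the self-consistent field. This gives a dense set of data with unique solutions. The passage from a dense set to a residual set goes back to Orlicz \cite{Orl32}; see \cite{Gal26} for its use in fluid mechanics. See Section~\ref{sec-generic}.
\end{itemize}

For Theorem~\ref{thm-main} we build a chain reaction with no first event. A neutral packet number $n$ grazes the wall at time about $2^{-n}$. If it feels a field of a certain tiny size $\delta_n$, its two species separate, and their dipole produces the larger field $\delta_{n-1}$ at the next packet. A relay of dipole signals across scales is also the scheme of \cite{HWX26}, where the amplification is driven by arbitrarily fast particles. Here it must be supplied by a smooth wall.
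\begin{itemize}
\item \textit{Super-polynomial gain.} Smoothness of the datum makes the mass of a packet smaller than any power of its size, and the gain has to exceed the inverse of this mass. We send the packet over $k$ corrugated mirrors, which mix it, and then over $k$ mirrors which undo the mixing, with $k\to\infty$ as $n\to\infty$. A small push in the middle spoils the reversal, as in an echo experiment \cite{GOM67}.

\item \textit{Accurate reversal.} Reflection in the graph of $-g$ is exactly inverse to reflection in the graph of $g$. The transport between two corrugated mirrors is made linear to high order by auxiliary mirrors. This step adapts the control of jets of billiard maps by perturbations of the boundary \cite{BDLGT22,Glu23} to the limit of vanishing grazing angle. See Section~\ref{sec-mirrors}.

\item \textit{A robust switch.} A last mirror converts the error of the reversal into a kick of prescribed size. The output of a packet is therefore insensitive to the exact size of its input, and the whole cascade is obtained from Schauder's theorem. The main point to check is that a packet does not disturb itself before its most sensitive phase is over. See Sections~\ref{sec-packet} and \ref{sec-proof}.
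\end{itemize}

\subsection{Notation}

We write $z=(x,v)$, and $|A|$ is the Lebesgue measure of a set $A$. The function $\sd\in C^\infty(\bar\Omega)$ is positive in $\Omega$ and equals the distance to $\partial\Omega$ near $\partial\Omega$. We fix a smooth function $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. The dependence of constants is specified in each section.

\section{The Green function and the characteristics}

\subsection{Estimates on the electric field}

Let $G$ be the Dirichlet Green function, $\Delta_xG(x,y)=\delta_y$, and put $\sE[\rho](x)=\int_\Omega\nabla_xG(x,y)\rho(y)\dd y$. The maximum principle gives $|G|\le(4\pi|x-y|)^{-1}$. The rescaled Schauder estimates \cite[Chapter 6]{GT01} then give
\begin{equation}\label{eq-Green}
|\partial_x^a\partial_y^bG(x,y)|\le C|x-y|^{-1-|a|-|b|},\qquad|a|+|b|\le3.
\end{equation}
Two points of $\bar\Omega$ are joined in $\bar\Omega$ by a curve of length comparable to their distance. Hence $\nabla_xG$ changes by at most $Cr|x-y|^{-3}$ when $x$ or $y$ moves by $r\le|x-y|/2$.

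\begin{lemma}\label{lem-field}
The following hold with $C=C(\Omega)$.
\begin{enumerate}[(i)]
\item $\|\sE[\rho]\|_\infty\le C\|\rho\|_\infty$, \ $|\sE[\rho](x)-\sE[\rho](x')|\le C\|\rho\|_\infty\,\omega(|x-x'|)$, and
\[
\int_\Omega\frac{|\rho(y)|}{|x-y|^2}\dd y\le C\|\rho\|_{5/3}^{5/9}\|\rho\|_\infty^{4/9}.
\]
\item Let $\rho_1,\rho_2\le A$ be the images of one positive measure under two maps $Y_1,Y_2$ with $|Y_1-Y_2|\le r$. Then $\|\sE[\rho_1]-\sE[\rho_2]\|_\infty\le CA\,\omega(r)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) follows from \eqref{eq-Green} by splitting the integral into a ball and its complement. For (ii), the region $|x-Y_1|\le2r$ contributes $CAr$. The rest contributes at most $Cr\int_{|x-y|>2r}\rho_1|x-y|^{-3}\dd y\le CA\,\omega(r)$.
\end{proof}

In particular, if densities bounded by $A$ are transported with speeds at most $\sQ$, their field satisfies
\begin{equation}\label{eq-modulus}
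|E(t,x)-E(t',x')|\le C(1+\sQ)A\,\omega(|t-t'|+|x-x'|).
\end{equation}

\subsection{The reflected flow}

The function $\gb(x,v)=\sd(x)+|v\cdot\nabla\sd(x)|$ vanishes exactly on the grazing set and is unchanged by reflections. For an admissible field on $[0,T]$, let $\gb_E^\pm(z)=\min_t\gb(Z^\pm(t,z))$ if this characteristic is regular, and $\gb_E^\pm(z)=0$ otherwise.

\begin{lemma}\label{lem-flow}
Let $E$ be admissible and $|E|\le B$.
\begin{enumerate}[(i)]
\item Let $E_j\to E$ uniformly, with $E_j$ admissible, and let $z_j\to z\in\Pi$. If the characteristic of $z$ is regular, so are those of $z_j$ for large $j$. Moreover $X_j$, $|V_j|$ and $\gb(Z_j)$ converge uniformly in $t$, and $V_j(t)$ converges whenever $X(t)\in\Omega$.
\item For $0<\eta\le1$ we have $|\{z:|v|\le R_0,\ \gb_E^\pm(z)\le\eta\}|\le C(\Omega,R_0,B,T)\,\eta$. Up to null sets, $Z^\pm(t,\cdot)$ is a measure preserving bijection of $\Pi$.
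\end{enumerate}
\end{lemma}
\begin{proof}
Extend the fields across $\partial\Omega$. By Osgood's criterion the motion between reflections is unique, and hence it depends continuously on the field and on the initial point. The time of a transversal contact is continuous as well. This proves (i).

The flow at time $t$ is a homeomorphism between the open sets on which the forward and the backward characteristics are regular and end in $\Omega$. It preserves measure if $E$ is smooth. By (i), applied in both directions of time to mollified fields, it does so in general.

Along a characteristic with $|v|\le R_0$, the function $\gb$ is Lipschitz in time and $|\frac{\mathrm d^2}{\mathrm dt^2}\sd(X)|$ is bounded between reflections, with a constant $K=K(\Omega,R_0,B,T)$. As long as $\gb\ge\eta$, consecutive reflections are therefore at least $2\eta/K$ apart, and the characteristic can be continued. So if $\gb_E^\pm(z)\le\eta$, there is a first time at which $\gb\le\eta$. At the preceding multiple of $\eta/K$ the characteristic lies in $\{\gb\le2\eta,\ |v|\le R_0+BT\}$, a set of measure $O(\eta^2)$. There are at most $KT/\eta+1$ such multiples. (The points which lie on the wall at a given time form a null set, since at nearby times they lie in a thin layer.) This gives the estimate in (ii). The last assertion follows by letting $\eta\to0$, forward and backward in time.
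\end{proof}

\subsection{Unfolding}\label{subsec-unfold}

Fix a small $r_0=r_0(\Omega)$. On $\bar\Omega\cap B(x_0,r_0)$ we use a chart $y(x)$ and an involution $\iota$. If $\dist(x_0,\partial\Omega)>r_0$, then $y=x$ and $\iota=\mathrm{Id}$. Otherwise $y_3=\sd(x)$, $(y_1,y_2)$ are coordinates of the nearest boundary point, and $\iota y=(y_1,y_2,-y_3)$. These charts are uniformly smooth and bi-Lipschitz. On the wall, $Dy$ conjugates $\mathcal R_x$ to $\iota$.

For a regular characteristic which stays in the ball, put $\tilde X=\iota^jy(X)$, where $j$ counts the reflections. Then $\tilde X$ is $C^1$, and between reflections
\begin{equation}\label{eq-unfold}
\ddot{\tilde X}=\iota^j\big(D^2y(X)(V,V)+\mu_\pm Dy(X)E(t,X)\big).
\end{equation}
For two such characteristics, $|X-Y|$ is comparable to $\min_{i=0,1}|\tilde Y-\iota^i\tilde X|$.

\section{Global existence and generic uniqueness}\label{sec-generic}

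In this section the data satisfy $0\le\mathring f^\pm\le R_0$ and vanish for $|v|>R_0$.

\subsection{The bound on the velocities}

\begin{proposition}\label{prn-velocity}
There is $\sQ_*=\sQ_*(\Omega,\mu,R_0,T)$ such that, for any strong solution on $[0,T]$, every regular characteristic with $|V(0)|\le R_0$ satisfies $|V|\le\sQ_*$.
\end{proposition}
\begin{proof}
Constants depend on $\Omega,\mu,R_0$. Let $j=\int v(f^+-f^-)\dd v$, so that $\partial_t(\rho^+-\rho^-)=-\operatorname{div}j$. The derivative of $\frac12\iint|v|^2(f^++\mu^{-1}f^-)$ is $\int j\cdot E$, and that of $\frac12\int|E|^2$ is $-\int j\cdot E$. Thus the kinetic energy is bounded, and $\|\rho^\pm\|_{5/3}\le C$ by the usual interpolation.

Let $\sQ=\sQ(t)$ be $1$ plus the supremum on $[0,t]$ of the speeds of the characteristics in the statement. Lemma~\ref{lem-field} gives $|E|\le C\sQ^{4/3}$ on $[0,t]$. Put
\[
\sP=\sQ^{3/4},\qquad\Delta=c\,\sQ^{-5/4},
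\]
with $c$ small. Let $X$ be one of these characteristics and let $I\subset[0,t]$ be an interval of length at most $\Delta$. We claim that
\begin{equation}\label{eq-Pfaff}
\int_I\iint\frac{f^\pm(s,x,v)}{|x-X(s)|^2}\dd x\dd v\dd s\le C\sQ\Delta.
\end{equation}

During $I$ every particle moves by at most $r_0/10$. Those which are at some time at distance $r_0/2$ or more from $X$ contribute $C\Delta$. The others remain in the chart centred at $X(\inf I)$. By \eqref{eq-unfold}, their speeds and their unfolded velocities vary by at most $C\sQ^2\Delta\le\sP/4$, and the same is true of $X$. Let
\[
\varrho(s,x,v)=\min_{i=0,1}|Dy(x)v-\iota^i\dot{\tilde X}(s)|.
\]
The region $\min(|v|,\varrho)\le\sP$ carries a spatial density at most $C\sP^3$. By Lemma~\ref{lem-field} it contributes $C\sP^{4/3}\Delta=C\sQ\Delta$. The region $|x-X(s)|\le\sQ^{-2}$ contributes $C\sQ^3\sQ^{-2}\Delta$.

Let $Y$ be a characteristic which visits the remaining region, at time $s_0$ say. Its speed is at least $\sP/2$ throughout $I$, so the total mass of such characteristics is at most $C\sP^{-2}$. Both curves $D_i=\tilde Y-\iota^i\tilde X$ satisfy $|\dot D_i(s_0)|>\sP$ and $|\dot D_i-\dot D_i(s_0)|\le\sP/2$. The component of $D_i$ along $\dot D_i(s_0)$ therefore increases at a rate at least $\sP/2$, and
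\[
\int_I\min(\sQ^4,|D_i|^{-2})\dd s\le C\sQ^2/\sP.
\]
The remaining region thus contributes $C\sQ^2\sP^{-3}\le C\sQ\Delta$. This proves \eqref{eq-Pfaff}.

Reflections preserve speed. Summing \eqref{eq-Pfaff} over consecutive intervals gives $\sQ(t)\le\sQ(t_0)+C(t-t_0)\sQ(t)+C$ for $t_0<t$. Iterating over time steps of length $1/(2C)$ ends the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-existence}}

It suffices to prove the first assertion of the following proposition, since the solution can be restarted at time $T$.

\begin{proposition}\label{prn-construct}
For every $T>0$ there is a strong solution on $[0,T]$. Moreover, for $0<\eta<\frac12$ there is a strong solution on $[0,T]$ with a datum $\mathring f_\eta^\pm\le\mathring f^\pm$ such that $\|\mathring f^\pm-\mathring f_\eta^\pm\|_1\le C\eta$ and $\gb_E^\pm\ge\eta$ on $\{\mathring f_\eta^\pm>0\}$. Here $C=C(\Omega,\mu,R_0,T)$.
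\end{proposition}
\begin{proof}
Let $\mathcal K_L$ be the set of fields on $[0,T]\times\bar\Omega$ which are bounded by $L$ and have modulus of continuity $L\omega$ in $(t,x)$. It is compact and convex. For $E\in\mathcal K_L$, transport by $Z^\pm$ the data
\[
\mathring f^\pm(z)\;\chi\Big(\sup_t|V^\pm(t,z)|/\sQ_*\Big)\,\big(1-\chi(\gb_E^\pm(z)/\eta)\big).
\]
The last factor is omitted for the first assertion. Let $\mathcal F(E)$ be the field of the transported densities. Their speeds are at most $2\sQ_*$. By Lemma~\ref{lem-field} and \eqref{eq-modulus}, $\mathcal F$ maps $\mathcal K_L$ to itself for some $L=L(\Omega,\mu,R_0,T)$.

If $E_j\to E$, Lemma~\ref{lem-flow} and dominated convergence show that the spatial densities converge weakly at each time. As they are uniformly bounded, $\mathcal F(E_j)\to\mathcal F(E)$ pointwise, and hence uniformly. Schauder's theorem gives a fixed point, which is a strong solution with a datum below $\mathring f^\pm$. By Proposition~\ref{prn-velocity}, the first cutoff equals $1$ almost everywhere on $\{|v|\le R_0\}$. By Lemma~\ref{lem-flow}, the second removes a mass at most $C\eta$.
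\end{proof}

\subsection{Proof of Theorem~\ref{thm-generic}}

\begin{lemma}\label{lem-nongrazing}
Suppose that a strong solution on $[0,T]$ satisfies $\gb_E^\pm\ge\eta>0$ on $\{\mathring f^\pm>0\}$. Then it is the only strong solution with its datum.
\end{lemma}
\begin{proof}
We may assume that $\eta$ is small. Let $E'$ be the field of another solution, and suppose that $E=E'$ on $[0,t_0]$ with $0\le t_0<T$. We show that they agree on $[t_0,t_0+\Delta]$, where $\Delta>0$ depends only on $\eta$ and on the bounds of the two solutions.

For almost every $z\in\{\mathring f^\pm>0\}$, the two characteristics $X,X'$ have the same state at time $t_0$. Unfold both in the chart centred at $X(t_0)$, and let
\[
\mathcal D(t)=\max_\pm\operatorname*{ess\,sup}_z\sup_{t_0\le s\le t}\big(|\tilde X-\tilde X'|+|\dot{\tilde X}-\dot{\tilde X}'|\big).
\]
Lemma~\ref{lem-field} gives $\|E(t)-E'(t)\|_\infty\le C\omega(\mathcal D(t))$. By \eqref{eq-unfold}, the accelerations of $\tilde X$ and $\tilde X'$ are bounded. They differ by at most $C\omega(\mathcal D)$ when both characteristics have made the same number of reflections.

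If $\sd(X(t_0))\ge\eta/2$, there is no reflection. Otherwise $|\dot{\tilde X}_3|,|\dot{\tilde X}_3'|\ge\eta/4$ on the whole interval, and each characteristic reflects at most once. At a time $s\le t$ when only one of them has reflected, we have $|\tilde X_3(s)|\le|\tilde X(s)-\tilde X'(s)|\le\int_{t_0}^t\mathcal D$. These times have measure at most $8\eta^{-1}\int_{t_0}^t\mathcal D$. In both cases
\[
\mathcal D(t)\le C\int_{t_0}^t\omega(\mathcal D(s))\dd s,
\]
and Osgood's lemma gives $\mathcal D=0$.
\end{proof}

Fix $T$, and let $\mathcal S_T(\mathring f)$ be the set of fields of strong solutions on $[0,T]$ with datum $\mathring f\in\mathcal X$. By Proposition~\ref{prn-velocity}, all these sets lie in one compact set $\mathcal K_L$. Suppose that $\mathring f_j\to\mathring f$ and that $E_j\in\mathcal S_T(\mathring f_j)$ converge to $E$. The backward flows preserve measure and converge almost everywhere. Hence $f_j(t)$ converges in $L^1$ to the transport of $\mathring f$ by $E$, and $E\in\mathcal S_T(\mathring f)$.

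It follows that $\{\mathring f:\operatorname{diam}\mathcal S_T(\mathring f)<1/m\}$ is open in $\mathcal X$. It is dense by Proposition~\ref{prn-construct} and Lemma~\ref{lem-nongrazing}. Since $\mathcal X$ is complete, the intersection $\mathcal X_0$ of these sets over $T,m\in\mathbb N$ is a dense $G_\delta$. A datum in $\mathcal X_0$ determines the field, and so the solution. The compactness argument just given also proves the continuity statement.\qed

\section{The chain of mirrors}\label{sec-mirrors}

This section is about plane geometric optics, with no electric field. The grazing angle is $\alpha_0=\arcsin\theta$, and all estimates are uniform for small $\theta$.

\subsection{Reflections and flights}

Each mirror has its own orthonormal frame $(\xi,y)$, whose origin we call its vertex. Consider a line directed towards increasing $\xi$, descending or ascending, which crosses $\{y=0\}$ at $\xi=q$ with unsigned angle $\alpha$. Its coordinates are
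\[
(q,p),\qquad p=\theta^{-2}(\cos\alpha_0-\cos\alpha).
\]
The quotient $\alpha/\theta$ is a smooth function of $(p,\theta)$ near $(0,0)$. It equals $\sqrt{1+2p}$ at $\theta=0$, and $\partial_p\alpha=\theta$ at $p=0$.

The mirror $y=\theta g(\xi)$ reflects the descending line $(q,p)$ into the ascending line $T_g(q,p)=(q',p')$. If $\xi$ is the abscissa of the impact, then
\begin{equation}\label{eq-mirror}
q=\xi+\theta g(\xi)\cot\alpha,\qquad\alpha'=\alpha+2\arctan(\theta g'(\xi)),\qquad q'=\xi-\theta g(\xi)\cot\alpha'.
\end{equation}
These relations give $\sin\alpha\dd q\wedge\mathrm d\alpha=\sin\alpha'\dd q'\wedge\mathrm d\alpha'$, so that $T_g$ preserves area. They also give the exact identities
\begin{equation}\label{eq-inverse}
T_0=\mathrm{Id},\qquad T_{-g}=T_g^{-1}.
\end{equation}

The next vertex is placed at a distance $L\in\{1,2\}$ along the ascending line $(0,0)$, and its frame is rotated by $2\alpha_0$. An ascending line of the first frame is a descending line of the second. We call this change of coordinates the \emph{flight} $F_L$. By the law of sines it is given by
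\[
\alpha'=2\alpha_0-\alpha,\qquad(D+q')\sin\alpha'=(D-q)\sin\alpha,\qquad D=\frac L{2\cos\alpha_0},
\]
and it preserves area. The maps $F_L$ and $T_g$ are smooth in $\theta$ up to $\theta=0$. At the origin, the differentials of $F_L$ and of $T_g$, for $g=c\xi^2/4+O(\xi^3)$, are
\[
U_L=\begin{pmatrix}-1&L\\0&-1\end{pmatrix},\qquad K_c=\begin{pmatrix}1&0\\c&1\end{pmatrix}.
\]
They do not depend on $\theta$.

\subsection{Relays}

A \emph{relay} is a composition $F_{L_r}T_{g_{r-1}}\cdots F_{L_2}T_{g_1}F_{L_1}$, in which the $g_i=O(\xi^2)$ are polynomials whose coefficients are smooth in $\theta$ up to $\theta=0$.

We shall see that, to first order, a uniform transverse force replaces $U_L$ by the affine map
\begin{equation}\label{eq-forced}
w\mapsto U_Lw+\lambda\,(L^2/2,-L).
\end{equation}
The linear part $A$ of a relay then becomes $w\mapsto Aw+\lambda e$. We call $e$ the \emph{drift} of the relay. Let $\sR(q,p)=(-p,q)$.

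\begin{lemma}\label{lem-relay}
For every $J\ge2$ there are three relays which are equal to $\sR$, $\sR^{-1}$ and $\mathrm{Id}$ respectively, up to $O(|(q,p)|^{J+1})$. The third has drift $(1,0)$.
\end{lemma}
\begin{proof}
\noindent{\bf Step 1. The linear part.} We compute
\[
\sR_L:=U_LK_{1/L}U_L=\begin{pmatrix}0&-L\\1/L&0\end{pmatrix},\qquad\sR_1=\sR,\qquad\sR_L^2=-\mathrm{Id}.
\]
Joining such blocks by flat mirrors, we obtain relays with linear parts $\sR$, $\sR^3=\sR^{-1}$ and $\sR\,\sR_2^2\,\sR=\mathrm{Id}$.

In front of each we put $r=2J+4$ unit flights, each followed by a mirror with $c=2+2\cos(2\pi/r)$. The matrix $K_cU_1$ has trace $2\cos(2\pi/r)$, so it is conjugate to a rotation by $\pm2\pi/r$. Hence $(K_cU_1)^r=\mathrm{Id}$, and the linear forms $\ell_j=q\circ(K_cU_1)^j$, $1\le j\le J+2$, are pairwise non-proportional.

\noindent{\bf Step 2. The drift.} Take $\lambda=1$. The point $w_L=(0,-L/2)$ is fixed by \eqref{eq-forced} and by every $K_c$. A part of a relay with linear part $A$, all of whose flights have length $L$, therefore acts as $w\mapsto A(w-w_L)+w_L$. In the third relay, $w_1$ is fixed by the initial part and by the first block $\sR$. It is sent to $2w_2-w_1$ by $\sR_2^2$, and then to $w_1+2\sR(w_2-w_1)=w_1+(1,0)$.

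\noindent{\bf Step 3. The higher order terms.} Suppose that a relay $\mathcal P$ with linear part $A$ satisfies
\[
A^{-1}\mathcal P(w)=w+Y(w)+O(|w|^{m+1}),
\]
where $Y$ is homogeneous of degree $m$ and $2\le m\le J$. Preservation of area gives $\operatorname{div}Y=0$. Thus $Y=\nabla^\perp H:=(-\partial_pH,\partial_qH)$ with $H$ homogeneous of degree $m+1$.

By \eqref{eq-mirror}, adding $c_j\xi^{m+1}$ to $g_j$ changes $T_{g_j}$ by $(0,2(m+1)c_jq^m)+O(|w|^{m+1})$. This adds $2c_j\nabla^\perp(\ell_j^{m+1})$ to $Y$ and leaves the terms of lower degree unchanged. The polynomials $\ell_j^{m+1}$, $1\le j\le m+2$, are a basis of the homogeneous polynomials of degree $m+1$. So we can cancel $Y$ with coefficients $c_j$ that are smooth in $\theta$. Induction on $m$ ends the proof.
\end{proof}

\subsection{Corrugated mirrors}

Let $\eps>0$ be small. From now on we use the coordinates
\[
w=(Q,P)=(q,p)/\eps,
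\]
restricted to bounded sets. In these coordinates the error in Lemma~\ref{lem-relay} is $O(\eps^J)$.

Let $\gamma$ be smooth and $8$-periodic with mean zero, and let $\Gamma$ be its primitive with mean zero. We denote by $S_\gamma$ the reflection $T_g$ in the mirror
\[
g(\xi)=\tfrac12\eps^3\Gamma(\xi/\eps^2).
\]

\begin{lemma}\label{lem-corrugated}
We have $S_{-\gamma}=S_\gamma^{-1}$ and, with constants depending on $\gamma$ and on the bounded set,
\begin{align}
S_\gamma(w)&=\big(Q,P+\gamma(Q/\eps)\big)+O(\eps),\label{eq-S0}\\
S_\gamma(w')-S_\gamma(w)&=\big(0,\gamma(Q'/\eps)-\gamma(Q/\eps)\big)+O(|w'-w|).\label{eq-S1}
\end{align}
\end{lemma}
\begin{proof}
The first assertion is \eqref{eq-inverse}. For the others, let $u=Q/\eps$ and $\varsigma=\xi/\eps^2$. The first relation in \eqref{eq-mirror} reads $u=\varsigma+\frac\eps2\Gamma(\varsigma)\,\theta\cot\alpha$. Hence $\varsigma=u+\eps r_0(u,P)$, with $r_0$ bounded in $C^1$. The second relation gives $p'-p=g'(\xi)\,\mathcal H(p,g'(\xi),\theta)$, where $\mathcal H$ is smooth and $\mathcal H(0,0,\theta)=2$. Here $g'(\xi)=\frac\eps2\gamma(\varsigma)$. The third shows that $Q$ changes by $-\frac{\eps^2}2\Gamma(\varsigma)\,\theta(\cot\alpha+\cot\alpha')$. Altogether
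\[
S_\gamma(w)=\big(Q,P+\gamma(Q/\eps)\big)+\eps\,r(Q/\eps,P),
\]
with $r$ bounded in $C^1$. Both estimates follow.
\end{proof}

We use two profiles. The \emph{sawtooth} $\gamma$ depends on a small parameter $\kappa$. It is odd and satisfies
\[
|\gamma|\le4,\qquad\gamma(u)=-u\ \text{ for }|u|\le4-\kappa.
\]
The \emph{detector} $\gamma_*$ has mean zero and satisfies
\[
|\gamma_*|\le1,\qquad\gamma_*=1\ \text{ on }[-3,\tfrac15],\qquad\gamma_*=-1\ \text{ on }[\tfrac13,3].
\]

\subsection{The profile of the wall}

The \emph{chain of order $k$} is the sequence
\[
M_0\xrightarrow{\ \sR\ }M_1\xrightarrow{\ \sR\ }\cdots\xrightarrow{\ \sR\ }M_k\xrightarrow{\ \mathrm{Id}\ }M_k'\xrightarrow{\ \sR^{-1}}\cdots\xrightarrow{\ \sR^{-1}}M_1'\xrightarrow{\ \sR^{-1}}M_0'.
\]
The arrows are the relays of Lemma~\ref{lem-relay} with $J=k+2$. The mirror $M_0$ is flat and $M_0'$ acts by $S_{\gamma_*}$. For $1\le j\le k$, the mirror $M_j$ acts by $S_\gamma$ and $M_j'$ acts by $S_{-\gamma}$. The \emph{central ray} is the polygon through all the vertices, including those of the relays, extended by the incoming and outgoing half-lines $w=0$.

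\begin{lemma}\label{lem-wall}
For small $\eps$ and $\theta$, the chain can be placed in a plane with coordinates $(\bar x_1,\bar x_2)$ so that the first vertex has $\bar x_1=0$ and all directions are $O(\theta)$-close to the $\bar x_1$-axis. There is a smooth function $\mathcal W\le0$, supported in $[-C,C]$, such that $|\mathcal W^{(j)}|\le C_j\eps^{-2j}$ and the graph of $\theta\mathcal W$ coincides with each mirror near its vertex.

A curve whose tangent lines have bounded coordinates $w$ along a flight meets this graph only at the mirrors at the two ends of the flight, and transversally. The same holds along the two half-lines, where the curve lies in $\{\bar x_2>0\}$ for $|\bar x_1|\ge C-1$. The constants depend on $k$ and $\kappa$.
\end{lemma}
\begin{proof}
The central ray turns by $2\alpha_0$ at each vertex. Place it so that its two half-lines have opposite slopes and its highest vertex is at height $-\theta$. It is then the graph of $\theta\Lambda$, where $\Lambda$ is convex, has bounded slopes, and satisfies $\Lambda\ge1+|\bar x_1|/2$ for $|\bar x_1|\ge C-1$. Take a smooth $\mathcal W_*\le0$, supported in $[-C,C]$, with $\mathcal W_*\le\Lambda-1$.

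Choose $r_1$ so small that, within distance $r_1$ of its vertex, each mirror satisfies $|g'|\le\frac14$ and lies below $\{\bar x_2=0\}$. Using $\chi$, interpolate between the mirror, at distance at most $r_1/2$, and the graph of $\theta\mathcal W_*$, at distance at least $r_1$. This defines $\mathcal W$, and the bounds on its derivatives are clear.

Outside the $r_1/2$-neighbourhoods of the vertices we have $\mathcal W\le\Lambda-c$, while the curve is within $O(\eps\theta(1+|\bar x_1|))$ of the central ray. Inside such a neighbourhood, in the frame of the mirror, the curve has slope $\pm\theta(1+O(\eps))$ and the mirror has slope at most $\theta/4$ in absolute value. So they cross exactly once, and transversally.
\end{proof}

\section{The response of one packet}\label{sec-packet}

\subsection{Scales, wall and packets}

Let $h\ge2$ be an integer and $k=3h^2$. We use the chain of order $k$, with the value $\kappa=\kappa(k)$ fixed in the proof of Lemma~\ref{lem-switch}. The finitely many constants of Section~\ref{sec-mirrors} and of Lemmas~\ref{lem-path}--\ref{lem-switch} then depend only on $h$. Let $C(h)\ge h$ exceed twice each of them, including $C_j$ for $j\le h$ and the inverses of the smallness thresholds. Choose $h_n\to\infty$ so slowly that $C(h_n)\le n$ for large $n$, and let $k_n=3h_n^2$.

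Define the parameters of stage $n$ by
\begin{equation}\label{eq-scales}
\tau_n=2^{-n},\quad l_n=\tau_n^2,\quad\delta_n=e^{-(10/9)^n},\quad\theta_n=\eps_n^{h_n},\quad\theta_n\eps_n^{k_n+2}=l_n\delta_n,\quad\nu_n=l_n\eps_n.
\end{equation}
Here $\tau_n$ is the time of the stage, $l_n$ is the length scale of its chain, and $\delta_n$ is the field which triggers it. In the list
\[
1/n,\quad\tau_n,\quad\eps_n,\quad\theta_n,\quad\delta_n
\]
each term is eventually smaller than any fixed power of the preceding one. Moreover $\eps_n^{k_n}=\delta_n^{1+o(1)}$ and $\delta_{n-1}=\delta_n^{9/10}$.

All statements below are for large $n$, and the index is often omitted. \emph{The symbol $O(\cdot)$ now allows a factor $n^C$, with $C$ fixed.} Such a factor is absorbed by any positive power of $\tau$. Constants written $C_\Omega$ do not depend on $n$.

\medskip\noindent{\bf The wall.} With $\mathcal W_n$ from Lemma~\ref{lem-wall} and $n_1$ large, set
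\begin{gather*}
W=W_*+\sum_{n\ge n_1}W_n,\qquad W_*=-e^{-\log^2|x_1|}\,\chi(8x_3/x_1),\\
W_n=l_n\theta_n\,\mathcal W_n\Big(\frac{x_1-\tau_n}{l_n}\Big)\chi\Big(\frac{x_3-\tau_n}{l_n}\Big),
\end{gather*}
where $W_*=0$ for $x_1=0$. The function $W_n$ is supported within $O(l_n)$ of $(\tau_n,\tau_n)$, so the terms have disjoint supports. For fixed $j$ and large $n$ we have $\|W_n\|_{C^j}\le n^C\theta_n(l_n\eps_n^2)^{-j}$, which is summable. Hence $W$ is smooth and flat at the origin, and $W\le W_*\le0$. We fix a domain $\Omega$ as in Theorem~\ref{thm-main}.

\medskip\noindent{\bf The packets.} Put $(\bar x_1,\bar x_2)=(x_1-\tau,x_2)/l$. To a state $(x,v)$ we attach the line through $(\bar x_1,\bar x_2)$ with direction $(v_1,v_2)$, and the planar speed $\sigma=|(v_1,v_2)|$. Let $(Q,P)$ be the coordinates of this line in the frame of a mirror. Near the central ray and near $\sigma=1$,
\begin{equation}\label{eq-measure}
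\mathrm dx\dd v=(1+o(1))\,l\theta^2\eps^2\dd Q\dd P\dd x_1\dd\sigma\dd x_3\dd v_3,
\end{equation}
because $\sin\alpha\dd\alpha=\theta^2\dd p$. Using descending lines in the frame of $M_0$, define
\[
\mathcal B_n=\big\{|Q|,|P|\le1,\quad|x_1|,\,|\sigma-1|,\,|x_3-\tau|,\,|v_3|\le\nu\big\}\subset\Pi.
\]
Fix a smooth $8$-periodic function $0\le\psi\le1$, not identically zero, supported in $8\Z+[-\frac1{10},\frac1{10}]$. Let
\[
a_n=\psi\Big(\frac Q\eps\Big)\chi(2Q)\chi(2P)\chi\Big(\frac{2x_1}\nu\Big)\chi\Big(\frac{2(\sigma-1)}\nu\Big)\chi\Big(\frac{2(x_3-\tau)}\nu\Big)\chi\Big(\frac{2v_3}\nu\Big).
\]
Then $\int a_n\ge c|\mathcal B_n|$ with an absolute constant $c$. Also $|\mathcal B_n|=\delta_n^{o(1)}$, and $\|a_n\|_{C^j}\le\delta_n^{-o(1)}$ for each fixed $j$.

Packet $n$ will act on packet $n-1$ when they are near the points $y^n=(\tau_{n-1},0,\tau_n)$ and $x^n=(\tau_{n-1},0,\tau_{n-1})$ respectively. Let $G_n=-\partial_{x_2}\partial_{y_2}G(x^n,y^n)$. The domains $\tau_n^{-1}\Omega$ converge smoothly, on bounded sets, to $\{x_2>0\}$. By \eqref{eq-Green} and the maximum principle, their Green functions converge in $C^2$, away from the diagonal, to that of the half-space. The latter is $-x_2y_2/(2\pi|x-y|^3)$ to leading order at the boundary. Hence $2\pi\tau_n^3G_n\to1$. We define the $n$-th packet by
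\begin{equation}\label{eq-mass}
\mathring f_n=A_na_n,\qquad\int\mathring f_n=m_n:=\frac{\delta_{n-1}}{2G_n\theta_n\eps_n\tau_n}.
\end{equation}
It follows that, for each fixed $j$,
\begin{equation}\label{eq-amplitude}
A_n=\delta_n^{9/10+o(1)},\qquad\|\mathring f_n\|_{C^j}\le\delta_n^{9/10-o(1)}.
\end{equation}

\subsection{Paths through the chain}

A \emph{path} of stage $n$ is a curve on a time interval contained in $[0,16\tau]$ which starts in $\mathcal B_n$ at time $0$ and is reflected specularly. Between reflections, its acceleration $\mathbf a$ is measurable and satisfies $|\mathbf a|\le B\le\delta^{1/2}$. We write $w$ for the coordinates of the line attached to its current state.

\begin{lemma}\label{lem-path}
A path meets the mirrors of the $n$-th chain once each, in order and transversally, and it has no other contact with the wall. It satisfies
\begin{equation}\label{eq-passive}
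|w|\le C_0,\qquad|X_1-t|,\ |\sigma-1|,\ |X_3-\tau|,\ |V_3|\le3\nu,
\end{equation}
where $C_0$ depends on $k$ but not on $\kappa$. At a reflection, $w$ is transformed exactly by the map of the mirror. During a flight of length $L$ it changes, in the frame of the next mirror, by
\begin{equation}\label{eq-flight}
\frac{\eps^{k+1}}\delta\Big[\int_{-L}^0(-\xi,-1)\,\mathbf a_2\dd\xi+O(\eps\sup|\mathbf a|)\Big].
\end{equation}
Before the first mirror and after the last one it changes by $O(B/(\theta\eps))$.

The same conclusions hold, with larger constants, for a curve followed backward in time from a state of a path, with any acceleration bounded by $B$.
\end{lemma}
\begin{proof}
We use a continuity argument, assuming that \eqref{eq-passive} holds with doubled constants. The wall is invariant in $x_3$ where the path meets it, and elsewhere $W\le0$. So Lemma~\ref{lem-wall} gives the assertion on the contacts, and reflections change neither $\sigma$ nor $V_3$. Moreover $\dot X_1=\sigma(1+O(\theta^2))$. Since $B$ and $\theta^2$ are much smaller than $\nu$, the last four bounds in \eqref{eq-passive} follow. At an impact, the attached line passes through the point of impact, so it is reflected according to \eqref{eq-mirror}.

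During a flight, write the rescaled planar path as $y(\xi)$ in the frame of the next mirror. Then $q=\xi-y/y'$ and $\tan\alpha=-y'$, so
\[
\frac{\mathrm dq}{\mathrm d\xi}=\frac{yy''}{y'^2},\qquad\frac{\mathrm dp}{\mathrm d\xi}=-\frac{\sin\alpha\cos^2\alpha}{\theta^2}\,y''.
\]
Here $y=-\theta(\xi+O(\eps))$, $y'=-\theta(1+O(\eps))$ and $y''=l(\mathbf a_2+O(\eps|\mathbf a|))$. The abscissa $\xi$ runs from $-L+O(\eps)$ to $O(\eps)$. Since $l/(\theta\eps)=\eps^{k+1}/\delta$ by \eqref{eq-scales}, we obtain \eqref{eq-flight}. The two outer flights have rescaled length $O(1/\tau)$, and the same formulas give a change $O(l\tau^{-2}B/(\theta\eps))=O(B/(\theta\eps))$.

All these changes are $o(1)$. Each flight and each polynomial mirror acts by its linear part up to $O(\eps)$. By \eqref{eq-S0}, a corrugated mirror increases $|w|$ by at most $4+o(1)$. This gives $|w|\le C_0$ with $C_0$ independent of $\kappa$, and closes the argument. The inverse maps obey the same bounds, so the backward case is identical.
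\end{proof}

Let $t(M)$ be the $x_1$-coordinate of the vertex of a mirror $M$. Every path meets $M$ at time $t(M)+O(\nu)$. Define
\[
t_n'=t(M_{2k/3})+l/2,\qquad t_n=t(M'_{2k/3+1})+l/2.
\]
Then $\tau_n<t_n'<t_n=\tau_n+O(l_n)$. A path meets exactly $2k/3$ corrugated mirrors during each of the intervals $[0,t_n']$ and $[t_n',t_n]$.

\begin{lemma}\label{lem-compare}
Consider accelerations bounded by $n\delta$.
\begin{enumerate}[(i)]
\item If two paths have the same state at time $0$, their positions differ by at most $\delta^{1/3-o(1)}$ on $[0,t_n']$. If they have the same state at time $t_n'$, the same bound holds on $[t_n',t_n]$.
\item If a curve has the same state as a path at time $t_n'$, their states at time $0$ differ by at most $\delta^{1/3-o(1)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Flights, polynomial mirrors and their inverses have Lipschitz constants depending only on $h$. For corrugated mirrors there is an extra factor $1/\eps$, by \eqref{eq-S1}. By Lemma~\ref{lem-path}, the line coordinates of the two curves on corresponding flights therefore differ by at most
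\[
r=O\big(\eps^{-2k/3}\delta/(\theta\eps)\big)=\delta^{1/3-o(1)}.
\]
Parametrize both curves by $x_1$. By \eqref{eq-mirror}, the abscissae of corresponding impacts differ by $O(r)$. So the heights $x_2(x_1)$ differ by $O(r)$, and the slopes differ by $O(r)$ outside a set of length $O(r)$. The planar speeds differ by $O(\delta)$. Since $\mathrm dt/\mathrm dx_1=\sigma^{-1}\sqrt{1+x_2'(x_1)^2}$, the times at which they reach a given abscissa differ by $O(r)$. Finally $x_3$ and $v_3$, as functions of time, differ by $O(\delta)$. Hence the positions at equal times differ by $O(r)$. At time $0$ both curves are on the incoming flight, so their velocities differ by $O(r)$ as well.
\end{proof}

\subsection{The switch}

Let $\mathcal O_n=\{(t,x):\tau_n\le t\le t_n,\ x\in\bar\Omega,\ |x-(\tau_n,0,\tau_n)|\le nl_n\}$. Every path of stage $n$ lies in $\mathcal O_n$ while it crosses the middle relay. We consider the following conditions on an admissible field.
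\begin{itemize}
\item[$(\mathrm H1)_n$] $|E|\le\delta_n^{9/10}$ on $[0,t_n]\times\bar\Omega$.
\item[$(\mathrm H2)_n$] $|E|\le n\delta_n$ for $t\le t_n$ and $x_3\ge\frac34\tau_n$.
\item[$(\mathrm H3)_n$] There is a constant $\beta\in[\frac12,2]$ such that $|E_2-\beta\delta_n|\le\tau_n^{1/2}\delta_n$ on $\mathcal O_n$.
\end{itemize}

\begin{lemma}\label{lem-switch}
Assume $(\mathrm H1)_{n-1}$, $(\mathrm H2)_n$ and $(\mathrm H3)_n$. There is a function $\mathsf j$ on $\{a_n>0\}$ with
\[
|\mathsf j|\le1,\qquad\int a_n\mathsf j\dd z\ge\frac45\int a_n\dd z,
\]
such that for $t\le t_{n-1}$
\begin{equation}\label{eq-dipole}
X^-(t,z)-X^+(t,z)=2\theta\eps\big[(t-\tau)_+\,\mathsf j(z)\,e_2+O(l)\big].
\end{equation}
\end{lemma}
\begin{proof}
Since $\delta_{n-1}^{9/10}\le\delta^{3/4}$, the characteristics of both species issued from $\mathcal B_n$ are paths on $[0,t_{n-1}]$. Fix one of them. Let $w_j=(Q_j,P_j)$ be its line on leaving $M_j$, and $w_j'=(Q_j',P_j')$ its line on arriving at $M_j'$. Put $u_j=w_j'-w_j$.

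\noindent{\bf Step 1. The errors in the relays.} For $1\le j\le k$ we can write
\begin{equation}\label{eq-pseudo}
w_j=S_\gamma(\sR w_{j-1}+b_{j-1}),\qquad w_{j-1}'=\sR^{-1}S_{-\gamma}w_j'+b_{j-1}'.
\end{equation}
By Lemma~\ref{lem-relay} and \eqref{eq-flight}, the error $b_j$ or $b_j'$ is $O(\eps^{k+2}+\eps^{k+1}\sup|E|/\delta)$, the supremum being taken along the path in the relay concerned. For the relays completed before $t_n$, this is $O(\eps^{k+1})$ by $(\mathrm H2)_n$. The other relays are those giving $b_j'$ with $j\le2k/3$. For them it is $O(\eps^{k+1}\delta^{-1/4})=O(\eps^{2k/3+2})$, because $\eps^{k/3-1}=\delta^{1/3+o(1)}$. In all cases
\begin{equation}\label{eq-errors}
|b_j|+|b_j'|=O(\eps^{j+2}),\qquad0\le j\le k-1.
\end{equation}

In the middle relay, $(\mathrm H2)_n$, $(\mathrm H3)_n$ and \eqref{eq-flight} show that a flight of length $L$ adds the vector $\eps^{k+1}[\mu_\pm\beta(L^2/2,-L)+O(\tau^{1/2})]$. The differentials of the factors of the relay are within $O(\eps)$ of their values at the origin. Since the relay is $\mathrm{Id}+O(\eps^{k+2})$ and has drift $(1,0)$,
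\begin{equation}\label{eq-middle}
u_k=\eps^{k+1}\big[\mu_\pm\beta\,(1,0)+O(\tau^{1/2})\big].
\end{equation}

\noindent{\bf Step 2. Amplification.} The first relation in \eqref{eq-pseudo} is equivalent to $w_{j-1}=\sR^{-1}S_{-\gamma}w_j-\sR^{-1}b_{j-1}$. Subtract it from the second, and use \eqref{eq-S1}, \eqref{eq-errors} and $\sR^{-1}(0,1)=(1,0)$. We obtain
\begin{equation}\label{eq-recursion}
u_{j-1}=\big(\gamma(Q_j/\eps)-\gamma(Q_j'/\eps),\,0\big)+O(|u_j|+\eps^{j+1}).
\end{equation}
By downward induction from \eqref{eq-middle}, every characteristic satisfies $u_j=O(\eps^{j+1})$ for $0\le j\le k$.

Call the characteristic \emph{good} if $\dist(Q_j/\eps,4+8\Z)\ge2\kappa$ for all $1\le j\le k$. For these $j$ we have $|Q_j'-Q_j|/\eps=O(\eps)$. Along a good characteristic, therefore, $\gamma'=-1$ between $Q_j/\eps$ and $Q_j'/\eps$, and the main term in \eqref{eq-recursion} is $((Q_j'-Q_j)/\eps,0)$. It follows that
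\begin{equation}\label{eq-phase}
Q_0'/\eps=Q_0/\eps+\mu_\pm\beta+O(\tau^{1/2}).
\end{equation}

\noindent{\bf Step 3. Most characteristics are good.} Suppose that the condition fails at $M_j$. At the time $t(M_j)+l/2$, the state then satisfies \eqref{eq-passive} and $\dist(Q/\eps,4+8\Z)\le3\kappa$ in the frame of $M_j$. By \eqref{eq-measure}, these states form a set of measure at most $C\kappa|\mathcal B_n|$, with $C$ depending on $k$ but not on $\kappa$. The flow preserves measure, $a_n\le1$, and $\int a_n\ge c|\mathcal B_n|$. We can therefore fix $\kappa=\kappa(k)$ so that the points $z$ for which at least one of the two characteristics is not good carry at most one tenth of $\int a_n$.

\noindent{\bf Step 4. Detection.} Define
\[
\mathsf j(z)=\tfrac12\big[\gamma_*(Q_0'^-/\eps)-\gamma_*(Q_0'^+/\eps)\big],
\]
where the superscripts indicate the species. On $\{a_n>0\}$, Lemma~\ref{lem-path} shows that $Q_0/\eps$ is within $\frac1{10}+o(1)$ of $8\Z$. If both characteristics are good, \eqref{eq-phase} gives
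\[
Q_0'^+/\eps\in8\Z+[\tfrac13,3],\qquad Q_0'^-/\eps\in8\Z+[-3,\tfrac15],
\]
so that $\mathsf j(z)=1$. As $|\mathsf j|\le1$ everywhere, the lower bound on $\int a_n\mathsf j$ follows from Step 3.

For every $z\in\{a_n>0\}$ we have $u_0=O(\eps)$, and $w_0$ is within $O(\eps)$ of the initial line coordinates. By \eqref{eq-S0} and Lemma~\ref{lem-path}, the coordinates on the outgoing flight satisfy
\[
P^--P^+=2\mathsf j(z)+O(\eps).
\]

It remains to compare positions. Since $\dot X_1=\sigma(1+O(\theta^2))$, the first and third components of $X^--X^+$ are $O(\theta^2)$. Before the first reflection, the second component is $O(\delta)$. For $|t-\tau|=O(l)$, each path is within vertical distance $O(l\theta\eps)$ of the central ray. On the outgoing flight we have $\alpha-\alpha_0=\theta\eps(P+O(\eps))$, so the height of a path above the central ray is $\theta\eps[(t-\tau)P+O(l)]$. Together these estimates prove \eqref{eq-dipole}.
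\end{proof}

\subsection{The field of one packet}

Given an admissible field $E$, let $f_n^\pm$ be the transports of $\mathring f_n$ by $Z^\pm$. Let $E^n=\sE[\int(f_n^+-f_n^-)\dd v]$ be the field which they create. As long as the speeds are at most $2$, Lemma~\ref{lem-field} gives
\begin{equation}\label{eq-trivial}
|E^n|\le C_\Omega A_n.
\end{equation}
This bound is much larger than $\delta_n$. Part (i) of the next lemma shows that the packet nevertheless does not disturb itself.

\begin{lemma}\label{lem-emit}
\begin{enumerate}[(i)]
\item If $(\mathrm H2)_n$ holds, then $|E^n|\le\delta_n^{6/5}$ on $[0,t_n]\times\bar\Omega$.
\item Under the assumptions of Lemma~\ref{lem-switch}, $|E^n|\le C_\Omega\delta_{n-1}$ for $t\le t_{n-1}$ and $x_3\ge\frac34\tau_{n-1}$. Moreover there is a constant $\bar\beta\in[\frac45,1]$ such that
\[
E_2^n=(\bar\beta+O(\tau_n))\,\delta_{n-1}\quad\text{on }\mathcal O_{n-1}.
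\]
\end{enumerate}
\end{lemma}
\begin{proof}
(i) All the curves used here stay in $\{x_3\ge\frac34\tau\}$, by Lemma~\ref{lem-path}. For $t\le t_n'$, Lemmas~\ref{lem-compare}(i) and \ref{lem-field}(ii) give $|E^n|\le A_n\delta^{1/3-o(1)}$.

Next take a point in the support of $f_n^+(t_n')$ or of $f_n^-(t_n')$, and follow it backward with each of the two forces. Lemma~\ref{lem-compare}(ii) gives
\[
\|f_n^+(t_n')-f_n^-(t_n')\|_\infty\le\|\nabla\mathring f_n\|_\infty\,\delta^{1/3-o(1)}\le A_n\delta^{1/3-o(1)}.
\]
For $t\in[t_n',t_n]$, let $\tilde f(t)$ be the transport of $f_n^+(t_n')$ by the flow of the \emph{negative} species. Then $\|\tilde f(t)-f_n^-(t)\|_\infty\le A_n\delta^{1/3-o(1)}$, and Lemma~\ref{lem-field}(i) bounds the field of this difference. The field of $f_n^+(t)-\tilde f(t)$ obeys the same bound, by Lemmas~\ref{lem-compare}(i) and \ref{lem-field}(ii). We conclude by \eqref{eq-amplitude}, since $\frac9{10}+\frac13>\frac65$.

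(ii) We have
\[
E^n(t,x)=\int\mathring f_n(z)\big[\nabla_xG(x,X^+(t,z))-\nabla_xG(x,X^-(t,z))\big]\dd z.
\]
If $x_3\ge\frac34\tau_{n-1}=\frac32\tau$, then $|x-X^\pm|\ge\tau/3$. For $t\le t_{n-1}$, \eqref{eq-dipole} gives $|X^+-X^-|\le5\theta\eps\tau$. Hence $|E^n|\le C_\Omega m_n\theta\eps\tau^{-2}\le C_\Omega\delta_{n-1}$, by \eqref{eq-Green} and \eqref{eq-mass}.

On $\mathcal O_{n-1}$ we have $t-\tau=\tau+O(l)$ and $|x-x^n|=O(l)$. The segment between $X^+$ and $X^-$ lies in $\{x_2>0\}$, within $O(l)$ of $y^n$. Along it, by \eqref{eq-Green}, $\partial_{x_2}\partial_{y_2}G=-G_n+O(l\tau^{-4})$, and the other mixed derivatives are $O(\tau^{-3})$. With $\bar\beta=\int a_n\mathsf j/\int a_n$, formula \eqref{eq-dipole} now gives
\[
E_2^n=2G_n\theta\eps\tau\,m_n\,(\bar\beta+O(\tau)),
\]
which is the assertion, by \eqref{eq-mass}.
\end{proof}

\section{The loss of uniqueness}\label{sec-proof}

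We now prove Theorem~\ref{thm-main}. For convenience the two solutions will branch at time $0$, and the initial time will be $-T$. Fix a large $n_0$, and put
\[
T=t_{n_0},\qquad F=\sum_{n\ge n_0}\mathring f_n.
\]
By \eqref{eq-amplitude}, $F$ is smooth, and each of its $C^j$ norms tends to zero as $n_0\to\infty$. We may also assume that $\sum_{n\ge n_0}\|\mathring f_n\|_{C^1}\le1$, and that $\Omega$ coincides with $\{x_2>W\}$ in $B(0,3T)$.

Let $\mathcal K$ be the set of fields on $[0,T]\times\bar\Omega$ which satisfy $(\mathrm H1)_n$--$(\mathrm H3)_n$ for all $n\ge n_0$, together with
\begin{equation}\label{eq-K}
|E(t,x)-E(t',x')|\le\omega(|t-t'|+|x-x'|).
\end{equation}
This set is convex, and it is compact in the uniform norm. It is not empty, since it contains the field $\delta(t)e_2$, where $\delta(0)=0$, $\delta(t)=\delta_n$ on $[\tau_n,t_n]$, and $\delta$ is affine in between. For $E\in\mathcal K$ define
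\[
\mathcal F(E)=\sum_{n\ge n_0}E^n.
\]

\medskip\noindent{\bf Step 1. All characteristics are regular.} Assume only that $E$ is admissible and satisfies $(\mathrm H1)_n$ for $n\ge n_0$. Consider a characteristic issued from $\mathcal B_n$. For $t\le\min(T,16\tau_n)$ we have $|E|\le\delta_{n-4}^{9/10}\le\delta_n^{1/2}$, so Lemma~\ref{lem-path} applies.

If $16\tau_n<T$, the particle has $X_2>0$ and $V_2>0$ at time $16\tau_n$. Since $\log_2(10/9)>\frac18$, the conditions $(\mathrm H1)$ imply $|E|\le\exp(-t^{-1/8})$ on $[0,t]\times\bar\Omega$ for $0<t\le T$. Until a further contact with the wall, we therefore have, for $t\ge16\tau_n$,
\[
|X_1-t|\le t/10,\qquad|X_3|\le X_1/8,\qquad X_2\ge-\exp(-t^{-1/8}).
\]
At such points $W\le W_*=-\exp(-\log^2X_1)<X_2$. So there is no further contact. The characteristic is regular on $[0,T]$, has speed at most $2$, and stays in $B(0,3T)$. In particular \eqref{eq-trivial} holds on $[0,T]$.

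\medskip\noindent{\bf Step 2. The map $\mathcal F$ preserves $\mathcal K$.} Condition \eqref{eq-K} follows from \eqref{eq-modulus}, because $\sum_{n\ge n_0}A_n$ is small. Fix $n\ge n_0$ and $t\le t_n$. We separate four groups of packets.

\emph{The packets $j\ge n+2$.} By \eqref{eq-trivial} and \eqref{eq-amplitude}, their total field is at most $\delta_{n+1}^{1-o(1)}\le\delta_n^{11/10}$.

\emph{The packet $n$.} By Lemma~\ref{lem-emit}(i), its field is at most $\delta_n^{6/5}$.

\emph{The packets $n_0\le j<n$.} Since $t_n\le\frac34\tau_j$, packet $j$ is still on its incoming flight. It lies near $x_3=\tau_j\ge2\tau_n$, where $(\mathrm H2)_n$ applies, at a height at least $c\theta_j\tau_j$. This height is much larger than $n\delta_n$. The two backward characteristics from a point in the support of $f_j^+(t)$ or $f_j^-(t)$ thus avoid the wall, and their states differ by at most $Cn\delta_nt$. Hence
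\[
\|f_j^+(t)-f_j^-(t)\|_\infty\le Cn\tau_n\delta_n\|\mathring f_j\|_{C^1}.
\]
By Lemma~\ref{lem-field}, the total field of these packets is at most $C_\Omega n\tau_n\delta_n$.

\emph{The packet $n+1$.} By \eqref{eq-trivial}, its field is at most $\delta_n^{1-o(1)}$ everywhere. By Lemma~\ref{lem-emit}(ii), it is at most $C_\Omega\delta_n$ for $x_3\ge\frac34\tau_n$. On $\mathcal O_n$ its second component is $(\bar\beta+O(\tau_n))\delta_n$, with $\bar\beta\in[\frac45,1]$.

The first three groups together contribute $O(\tau_n\delta_n)$. Hence, if $n_0$ is large, $\mathcal F(E)$ satisfies $(\mathrm H1)_n$, $(\mathrm H2)_n$ and $(\mathrm H3)_n$ for every $n\ge n_0$.

\medskip\noindent{\bf Step 3. The two solutions.} As in the proof of Proposition~\ref{prn-construct}, Lemma~\ref{lem-flow} shows that $\mathcal F$ is continuous. By Schauder's theorem it has a fixed point $E\in\mathcal K$. Then $f^\pm=\sum_nf_n^\pm$ is a strong solution on $[0,T]$ with $f^+(0)=f^-(0)=F$. By $(\mathrm H3)_n$, its field satisfies
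\[
\|E(\tau_n)\|_\infty\ge\delta_n/4>0\qquad\text{for all }n\ge n_0.
\]

The other solution is obtained by transporting $F$, for both species, by the billiard flow. Then $f^+=f^-$ and $E=0$ for all times.

Step 1 applies to both fields. By Lemma~\ref{lem-flow}(i), each $f_n^\pm$ is continuous on $[0,T]\times\bar\Pi$. Since $\sum A_n<\infty$, both solutions are continuous there.

\medskip\noindent{\bf Step 4. The initial datum.} For $-T\le t\le0$, extend both solutions by
\[
f^\pm(t,x,v)=F(x-tv,v),\qquad E=0.
\]
On each $\mathcal B_n$ we have $x_2>0$ and $v_2<0$. So the particles remain in $\{x_2>0\}$ for negative times, and this is a smooth solution without reflections.

At time $-T$, each packet is compactly supported in $\Pi$. All but finitely many of them lie in the set
\[
\{-2T\le x_1\le-T/2,\quad|x_3|\le|x_1|/8,\quad x_2\ge0\}.
\]
There $W\le W_*\le-\exp(-\log^2(T/2))$, so they are at a fixed positive distance from the wall. Hence $\mathring f(x,v)=F(x+Tv,v)$ belongs to $C_c^\infty(\Pi)$.

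Shift time by $T$, and continue the solution with non-zero field beyond time $2T$ by Theorem~\ref{thm-existence}. This gives (i)--(iii). The last assertion of Theorem~\ref{thm-main} follows by increasing $n_0$.\qed

\end{document}
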